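\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hex}{\mathcal{H}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\qedsymbol}{{\bf q.e.d.}}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Tangent}[Lemma]{Tangent condition}
\newtheorem{Periodicity}[Lemma]{Periodicity condition}

\begin{document}
\title{The bound $12\pi$ for the Willmore energy\\ of tori with trivial spin structure}
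\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}

The Willmore energy of an immersed torus $f$ in $\R^3$ is
$\W(f)=\int H^2d\mu$. Up to reparametrization, immersed tori form two
regular homotopy classes \cite{Pi}, which are told apart by the induced
spin structure. The three non--trivial spin structures belong to the class
of the embedded tori. There the infimum of $\W$ is $2\pi^2$, by the theorem
of F.~C.~Marques and A.~Neves \cite{MN}. R.~Ni and P.~Wang have recently
extended this inequality to tori of any codimension \cite{NW}.

We call a torus \emph{twisted} if it lies in the other class. This means that
its spin structure is trivial, so that its Weierstra{\ss} spinor is doubly
periodic. The problem of minimizing $\W$ in each regular homotopy class was
studied by R.~Kusner \cite{Kus}, and for twisted tori the infimum is unknown.
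They are never embedded, so $\W\ge 8\pi$ by P.~Li and S.~T.~Yau \cite{LY}. The
double cover of the Clifford torus that belongs to the diagonal sublattice is
twisted and has energy $4\pi^2$. In Section~4.3 of \cite{Sch},
M.~U.~Schmidt treats the non--trivial spin structures. For the trivial one he
remarks that there is a degenerate spectral curve with first integral $12\pi$,
and suggests looking for the minimum.

We prove that $12\pi$ is a lower bound on an explicit open set of conformal
classes, and that it cannot be improved there. Let $E_2$ and $E_4$ be the
Eisenstein series with constant term $1$, and let
$E_2^*(\tau)=E_2(\tau)-3/(\pi\Im\tau)$. Define
\[
\Hex=\left\{\tau\ :\ \Bigl|E_2^*(\tau)\pm\sqrt{E_4(\tau)}\Bigr|
<\frac{3}{\pi\Im\tau}\ \text{ for both signs}\right\}.
\]
This open subset of the upper half plane is invariant under the modular group.
It contains the hexagonal class $\rho=e^{i\pi/3}$, where $E_2^*$ and $E_4$
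both vanish.

\begin{Theorem}\label{main}
\begin{description}
\item[(i)] Every smooth twisted torus in $\R^3$ whose conformal class lies in
$\Hex$ satisfies $\W\ge 12\pi$.
\item[(ii)] The infimum of $\W$ over the twisted tori in $\R^3$ of hexagonal
conformal class is equal to $12\pi$.
\end{description}
\end{Theorem}

So the infimum over all twisted tori is at most $12\pi<4\pi^2$, and the doubly
covered Clifford torus does not minimize in its regular homotopy class. The
bound (i) is a special case of an inequality for Dirac operators with complex
potentials (Theorem~\ref{comparison}). That inequality also applies to some
tori in $\R^4$ with non--trivial normal bundle, and to multiple Dirac
eigenvalues (Corollary~\ref{further}).

The result is a partial one. The set $\Hex$ is a small part of the moduli
space, and it does not contain the square class. We do not decide whether
twisted tori of other conformal classes can have energy below $12\pi$. Nor do
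we prove the conjecture of \cite{Sch} on the minimum of $\W$ in $\R^4$ in each
conformal class.

\subsection{A transformation of the variational problem}

We enlarge the space of competitors twice.
\begin{description}
\item[1. Potentials.] The Weierstra{\ss} representation \cite{Ta1} assigns to a
twisted torus a potential $U$ with $\W=4\int U^2$, and a periodic spinor in
the kernel of the corresponding Dirac operator. The Floquet multipliers of this
operator form the complex Fermi curve \cite{Sch,BPP}. The closing of the
surface makes the trivial multiplier a point of multiplicity at least four.
\item[2. Determinants.] We replace the Fermi curve by an entire function
$\Delta$ of two variables that defines it. The energy becomes the exponent of
a power law in the growth of $\Delta$. The quaternionic symmetry of the
operator fixes the sign of $\Delta$ at all real multipliers. The closing
condition says that $\Delta$ has a zero of order four.
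\end{description}
A bound on the growth, a sign condition and a prescribed zero are all preserved
under sums. So the second problem is convex, and a single linear identity can
prove a lower bound. No minimizer and no deformation of spectral curves is
needed.

\subsection{The solution of the transformed problem}

The identity is the residue theorem on a comparison curve $C$. We take for $C$
a spectral curve of the elliptic Calogero--Moser system \cite{Kr}, written in
the form used in \cite{DP}. Such curves are the components of the Fermi curves
with disconnected normalization in \cite{Sch}, and they also arise from minimal
tori with planar ends \cite{BT}. For Theorem~\ref{main}, $C$ is the Lam\'e
curve of the potential $6\wp$.

The poles of our one--form are the points where $C$ meets its complex
conjugate. We count these points twice: all of them with multiplicity, and the
real ones with signs. The two counts differ by six. For $\tau\in\Hex$ the whole
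difference comes from the trivial multiplier, where the zero of $\Delta$ removes
the residue. Hence all other poles are real and their residues have one sign.
If $\W\le12\pi$ they sum to zero, and this forces $\W=12\pi$.

Several ingredients have predecessors. Regularized determinants are a standard
description of Fermi curves \cite{Ku}. Combining the Euler--Jacobi residue
formula with signs at real points is classical in real algebraic geometry
\cite{Kh}. The double count is of the same kind as the one in \cite{BE} for the
critical points of the Green function of a torus \cite{LW}.

Section~\ref{bloch} constructs $\Delta$. Section~\ref{disconnected} proves the
general inequality. Section~\ref{weierstrass} applies it and constructs the
tori required in Theorem~\ref{main}~(ii).

\section{The Bloch theory}\label{bloch}

\subsection{The Dirac operator and its symmetries}

Let $T=\C/\Lambda$ have area $A$, and put
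\[
c=\pi/A,\qquad \Gamma=c\Lambda .
\]
The lattice $\Gamma$ has covolume $\pi c$. We give $T$ the invariant
probability measure, and all scalar products are antilinear in the first slot.
The functions $e_\kappa(z)=\exp(\kappa\bar z-\bar\kappa z)$, $\kappa\in\Gamma$,
are an orthonormal basis of $L^2(T)$. For a smooth complex function
$U=\sum U_\nu e_\nu$ on $T$ we set
\[
\W(U)=4\int_T|U|^2dx\,dy=\frac{4\pi}{c}\|U\|^2,\qquad
s=\frac{\W(U)}{2\pi}=\frac2c\|U\|^2 .
\]
For $k=(a,b)\in\C^2$ consider on $L^2(T,\C^2)$ the operator
\[
D(k)=D_0(k)-\U,\qquad
D_0(k)=\begin{pmatrix}\dbar+a&0\\0&b-\partial\end{pmatrix},\qquad
\U=\begin{pmatrix}0&\bar U\\U&0\end{pmatrix}.
\]
Multiplication by $\exp(a\bar z-bz)$ identifies $\ker D(k)$ with the solutions
of
\begin{equation}\label{dirac}
\dbar\psi_1=\bar U\psi_2,\qquad \partial\psi_2=-U\psi_1
\end{equation}
that have the multiplier $\gamma\mapsto\exp(a\bar\gamma-b\gamma)$. The diagonal
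entries of $D_0(k)$ act on $e_\lambda$ as $a+\lambda$ and $b+\bar\lambda$. So
$D_0(k)$ is invertible away from the \emph{free lines} $a\in\Gamma$ and
$b\in\bar\Gamma$.

The lattice $\Gamma$ acts on $\C^2$ by $k+\kappa=(a+\kappa,b+\bar\kappa)$. The
multipliers identify $X=\C^2/\Gamma$ with $(\C^*)^2$. Put
\[
\eta(a,b)=(-\bar b,-\bar a),\qquad
J(\psi_1,\psi_2)=(-\bar\psi_2,\bar\psi_1).
\]
For every $U$, including $U=0$, one has
\begin{equation}\label{symmetries}
D(k+\kappa)=e_\kappa^{-1}D(k)e_\kappa,\qquad D(\eta k)J=-JD(k).
\end{equation}
We call $k$ \emph{real} if $\eta k=k+\kappa$ for some $\kappa\in\Gamma$, that
is, if $a+\bar b\in\Gamma$. The real points form totally real planes in $\C^2$.
At a real point the antilinear map $J_k=e_\kappa J$ anticommutes with $D(k)$,
and $J_k^2=-1$. In particular $\ker D(k)$ has even dimension there.

Let $\sigma,\zeta,g_2$ be the Weierstra{\ss} functions and the invariant of
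$\Gamma$. By Legendre's relation there is a constant $G_2$ with
$\zeta(a+\kappa)-\zeta(a)=G_2\kappa+\bar\kappa/c$. The odd functions
\[
\vartheta(a)=\sigma(a)e^{-G_2a^2/2},\qquad
\vartheta^*(b)=\overline{\vartheta(\bar b)}
\]
have simple zeros on $\Gamma$ and on $\bar\Gamma$, respectively. They satisfy
\begin{equation}\label{theta}
\vartheta(a+\kappa)=\epsilon_\kappa e^{\bar\kappa(a+\kappa/2)/c}\vartheta(a),
\qquad
\vartheta^*(b+\bar\kappa)=\epsilon_\kappa e^{\kappa(b+\bar\kappa/2)/c}\vartheta^*(b),
\end{equation}
where $\epsilon_\kappa=1$ for $\kappa\in2\Gamma$ and $\epsilon_\kappa=-1$
otherwise.

\subsection{The determinant}

Away from the free lines, $M(k)=D_0(k)^{-1}\U$ lies in the Schatten class
$\mathcal S_3$. We use the regularized determinant
$\det_3(1-Y)=\prod_j(1-\lambda_j)e^{\lambda_j+\lambda_j^2/2}$, where the
$\lambda_j$ are the eigenvalues of $Y$. It is holomorphic on $\mathcal S_3$,
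bounded on bounded sets, and zero exactly where $1-Y$ is not invertible
\cite[Chapter~9]{Si}. Suppose that $N$ has finite rank and that $1-Y$ is the
product of $1-N$ and $1-Y'$, in either order. Then
\begin{equation}\label{product}
{\det}_3(1-Y)=\det(1-N)\,{\det}_3(1-Y')\,
\exp\bigl(\tr(Y-Y')+\tfrac12\tr(Y^2-Y'^2)\bigr).
\end{equation}
This is clear for matrices and follows in general by continuity.

The trace of $\frac12M^2$ diverges logarithmically. We renormalize it by
\begin{align*}
S(a,b)&=\lim_{R\to\infty}\Bigl(\sum_{\lambda\in\Gamma,\ |\lambda|\le R}
\frac1{(a+\lambda)(b+\bar\lambda)}-\frac2c\log R\Bigr),\\
t(a,b)&=\sum_\nu|U_\nu|^2S(a,b+\bar\nu).
\end{align*}

\begin{Lemma}\label{sum}
The functions $S$ and $t$ are holomorphic away from the free lines and
$\Gamma$--periodic, and $t\circ\eta=\bar t$. If $a$ is bounded and all factors
$a+\lambda$ and $b+\bar\lambda$ have modulus at least $\varepsilon>0$, then
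\[
S(a,b)=-\frac2c\log(1+|b|)+O(1),\qquad t(a,b)=-s\log(1+|b|)+O(1).
\]
The estimates remain valid if the terms containing a small factor are omitted,
or if this factor is replaced by one of modulus at least $\varepsilon$.
\end{Lemma}

\begin{proof}
Let $d=1+|b|$, and let $L$ be a large constant. The terms with
$|\lambda|\le Ld$ contribute $O(1)$, by comparison with the integral of
$(1+|w|)^{-1}(1+|w+\bar b|)^{-1}$ over $|w|\le Ld$. Each remaining term equals
$|\lambda|^{-2}+O(d|\lambda|^{-3})$. Since $\Gamma$ has density $1/(\pi c)$,
this proves convergence and the estimate for $S$. The estimate for $t$ follows
because $\sum|U_\nu|^2\log(2+|\nu|)<\infty$.

A fixed translation of the disc $|\lambda|\le R$ changes the sum by $O(1/R)$,
which gives periodicity. The substitution $\lambda\mapsto-\lambda$ gives
$\bar S=S\circ\eta$. Together with periodicity this gives
$\overline{S(a,b+\bar\nu)}=S(-\bar b,-\bar a+\bar\nu)$, and hence
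$\bar t=t\circ\eta$.
\end{proof}

Now define
\[
F(k)={\det}_3(1-M(k))\,e^{-t(k)},\qquad
\Delta(k)=\vartheta(a)\vartheta^*(b)F(k).
\]
By \eqref{symmetries}, $F$ is $\Gamma$--periodic.

\begin{Proposition}\label{determinant}
\begin{description}
\item[(i)] $\Delta$ extends to an entire function on $\C^2$.
\item[(ii)] Let $\psi^1,\dots,\psi^d$ and $\phi^1,\dots,\phi^d$ be orthonormal
bases of $\ker D(k_0)$ and $\ker D(k_0)^*$. Near $k_0$, $\Delta$ is the product
of a nowhere vanishing holomorphic function and $\det E$, where $E$ is a
holomorphic $d\times d$ matrix with
\[
E_{ij}=(a-a_0)\langle\phi^i_1,\psi^j_1\rangle
+(b-b_0)\langle\phi^i_2,\psi^j_2\rangle+O(|k-k_0|^2).
\]
\item[(iii)] $F\ge0$ at all real points away from the free lines.
\end{description}
\end{Proposition}

\begin{proof}
(i) Let $\Pi$ be the orthogonal projection onto $\ker D_0(k_0)$, which has
dimension at most two. Near $k_0$ the operator $D_0'=D_0+\Pi$ is invertible.
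Put $N=D_0'^{-1}\Pi$ and $M'=N+D_0'^{-1}\U$. Then
\[
1-M'=D_0'^{-1}D=(1-N)(1-M).
\]
Up to a nowhere vanishing factor, $\det(1-N)$ equals
$\vartheta(a)\vartheta^*(b)$ near $k_0$. Off--diagonal operators of finite rank
have trace zero, so
\begin{multline*}
t+\tr(M'-M)+\tfrac12\tr(M'^2-M^2)\\
=\tr N+\tfrac12\tr N^2+
\Bigl[t+\tfrac12\tr\bigl((D_0'^{-1}\U)^2-M^2\bigr)\Bigr].
\end{multline*}
Computing the last trace in the basis $e_\lambda$ shows that the bracket is the
series $t$ with $1$ added to each factor that vanishes at $k_0$. Thus the whole
expression is holomorphic near $k_0$. By \eqref{product}, $\Delta$ is
$\det_3(1-M')$ times a nowhere vanishing holomorphic function.

(ii) The operator $D(k_0)$ has index zero, since $M'$ is compact. Let $R$ send
$\psi^j$ to $\phi^j$ and vanish on $(\ker D(k_0))^\perp$. Then $B(k)=D(k)+R$ is
invertible near $k_0$, and $1-M'=(D_0'^{-1}B)(1-B^{-1}R)$. By \eqref{product},
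$\det_3(1-M')$ is a nowhere vanishing multiple of $\det(1-B^{-1}R)=\det E$,
where
\[
E_{ij}=\delta_{ij}-\langle\psi^i,B(k)^{-1}\phi^j\rangle .
\]
We have $B(k_0)\psi^j=\phi^j$, $B(k_0)^*\phi^i=\psi^i$ and
$B(k)-B(k_0)=\diag(a-a_0,b-b_0)$. The expansion of $E$ follows.

(iii) At a real point $M(k)$ commutes with $J_k$. Hence its non--real
eigenvalues come in conjugate pairs, and its real eigenvalues have even
algebraic multiplicity. So $\det_3(1-M)\ge0$. By Lemma~\ref{sum}, $t(k)$ is
real.
\end{proof}

\subsection{The energy as an exponent of growth}

\begin{Lemma}\label{asymptotic}
Let $\varepsilon>0$ be small, and let $b\to\infty$ with
$\dist(b,\bar\Gamma)\ge\varepsilon$. Then, uniformly for $|a|\le\varepsilon$,
\[
\Delta(a,b)=\vartheta^*(b)\,F_1(a,b)\,\bigl(a-r(a,b)\bigr),
\]
where $F_1\neq0$, $F_1=O(|b|^s)$ and $b\,r(a,b)\to\|U\|^2$.
\end{Lemma}

\begin{proof}
Let $G_b=(b-\partial)^{-1}$. Let $G^\perp$ be $(\dbar+a)^{-1}$ on the functions
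of mean zero, and $0$ on the constants. Put $M^\perp=\diag(G^\perp,G_b)\U$ and
$e=(1,0)\in L^2(T,\C^2)$. Then $M=M^\perp+a^{-1}e\,\langle e,\U\,\cdot\,\rangle$,
and $M^\perp$ stays bounded in $\mathcal S_3$.

The operators $G_b^*$ are bounded by $1/\varepsilon$ and tend strongly to zero.
The operators $G^\perp\bar U$ are compact and depend continuously on $a$.
Therefore $K=G^\perp\bar UG_bU$ tends to zero in norm. It follows that
$1-M^\perp$ is invertible for large $b$, and that
\[
(1-M^\perp)^{-1}e=(\varphi,G_bU\varphi),\qquad \varphi=(1-K)^{-1}1\to1
\text{ in }L^2 .
\]
Let $t^\perp$ be the series $t$ without the terms $\lambda=0$. Formula
\eqref{product} gives
\[
F={\det}_3(1-M^\perp)\,e^{-t^\perp}\Bigl(1-\frac ra\Bigr),\qquad
r=\langle G_b^*U,U\varphi\rangle .
\]
By Lemma~\ref{sum}, the function
$F_1=a^{-1}\vartheta(a)\det_3(1-M^\perp)e^{-t^\perp}$ has the stated properties.
Finally $|b|/|b+\bar\nu|\le1+|\nu|/\varepsilon$. By dominated convergence
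$\bar b\,G_b^*U\to U$ in $L^2$, and so $br\to\|U\|^2$.
\end{proof}

\section{Comparison with curves of disconnected normalization}
\label{disconnected}

\subsection{The comparison curves}

The operator $\Dc=b-c\,\partial_a$ preserves the first transformation law in
\eqref{theta} under the action of $\Gamma$ on $\C^2$. A \emph{comparison
function of degree $n\ge1$} is a function
\[
h=\Dc^n\vartheta+\lambda_{n-1}\Dc^{n-1}\vartheta+\dots+\lambda_0\vartheta,
\qquad \lambda_j\in\C .
\]
It transforms like $\vartheta(a)$, and its conjugate
$h^\eta(k)=\overline{h(\eta k)}$ transforms like $\vartheta^*(b)$. Let
$C\subset X$ be the zero set of $h$.

As a polynomial in $b$,
\[
h=\vartheta(a)b^n+\bigl(\lambda_{n-1}\vartheta(a)-nc\,\vartheta'(a)\bigr)b^{n-1}
+\dots .
\]
So $C$ is an $n$--sheeted covering of $\C/\Gamma$. Over $a=0$ there are $n-1$
finite points, counted with multiplicity, and the remaining sheet is the only
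end of $C$. By the implicit function theorem, $b$ is a coordinate on this end,
and
\begin{equation}\label{end}
a=\frac{nc}{b}+O(b^{-2}),\qquad \frac{da}{\partial_bh}=-(1+o(1))\,b^{-n}db .
\end{equation}
The Stein manifold $X$ contains no compact curve, so every component of $C$
contains the end. Hence $C$ is irreducible and $h$ is reduced.

Choose a basis $\beta_1,\beta_2$ of $\bar\Gamma$. Let $Z_N$ be the boundary of
the parallelogram with vertices $(N+\frac12)(\pm\beta_1\pm\beta_2)$ in the
$b$--plane. It has length $O(N)$, it keeps a fixed distance from $\bar\Gamma$,
and $|b|$ is comparable to $N$ on it. For large $N$ we regard $Z_N$ as a curve
on the end of $C$. It bounds a compact part $C_N$ of $C$.

The function $c\,\vartheta'(x)/\vartheta(x)-\bar x$ is $\Gamma$--periodic, and
the derivatives of $\vartheta'/\vartheta$ are elliptic. Consequently
$c^j\vartheta^{(j)}(x)/\vartheta(x)=\bar x^j+O(|x|^{j-1})$ for large $x$ at a
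fixed distance from $\Gamma$. Taking $x=-\bar b$, we obtain
\begin{equation}\label{conjugate}
h^\eta=-(1+o(1))\,\bar b^{\,n}\,\vartheta^*(b)\qquad\text{on }Z_N .
\end{equation}
In particular $h^\eta$ has only isolated zeros on $C$.

\subsection{Two counts of the intersection points}

For $p\in C$ let $I_p$ be the intersection number of $h=0$ and $h^\eta=0$ at
$p$. If $p$ is real, both curves have the same multiplicity $m_p$ at $p$, so
$I_p\ge m_p^2$. In particular the real points of $C$ are isolated. For a real
point let $\iota_p$ be the sum, over the branches of $C$ at $p$, of the local
winding numbers of $\bar a+b$ around its value at $p$. For all other points put
$\iota_p=0$.

We call a complex line in $\C^2$ \emph{positive} if $|db|>|da|$ on it, and
\emph{negative} if $|db|<|da|$. The involution $\eta$ interchanges the two
kinds.

\begin{Lemma}\label{count}
\begin{description}
\item[(i)] $I_p\ge\iota_p$ for all $p\in C$. If $I_p=\iota_p>0$, then $p$ is a
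real smooth point of $C$ with positive tangent, and $I_p=1$.
\item[(ii)] $\sum_{p\in C}(I_p-\iota_p)=2n$.
\end{description}
\end{Lemma}

\begin{proof}
(i) Only real points need an argument. Write a branch of multiplicity $l$ as
$p+(\alpha,\beta)u^l+O(u^{l+1})$. For a suitable angle $\theta$, the real part
of $e^{i\theta}(\bar\alpha\bar u^l+\beta u^l)$ has exactly $2l$ zeros on the
unit circle, all simple. So the winding number on this branch is at most $l$ in
modulus. It equals $l$ if the tangent is positive and $-l$ if it is negative.
Thus $\iota_p\le m_p\le m_p^2\le I_p$.

Equality forces $m_p=I_p=\iota_p=1$. Then the tangent differs from its image
under $\eta$, so it is positive or negative. Since $\iota_p=1$, it is positive.

(ii) Consider
\[
\Phi=\frac{h^\eta(a,b)\,\exp\bigl((ab+2|a|^2)/c\bigr)}
{\vartheta(a)^3\,\vartheta^*(\bar a+b)} .
\]
Under $k\mapsto k+\kappa$ the function $ab+2|a|^2$ increases by
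$\kappa b+2\kappa\bar a+3\bar\kappa a+3|\kappa|^2$. By \eqref{theta}, $\Phi$ is
therefore $\Gamma$--periodic. The factor $\vartheta^*(\bar a+b)$ vanishes
exactly at the real points. On the normalization of $C_N$, the local winding
numbers of $\Phi$ add up to
\[
\sum_{p\in C_N}I_p-3(n-1)-\sum_{p\in C_N}\iota_p .
\]
This sum is the winding number of $\Phi$ along $Z_N$. Let $q_N$ be the number
of points of $\bar\Gamma$ inside $Z_N$. By \eqref{end} and \eqref{conjugate},
the functions $h^\eta$, $\vartheta(a)$ and $\vartheta^*(\bar a+b)$ have winding
numbers $q_N-n$, $-1$ and $q_N$ along $Z_N$. So $\Phi$ has winding number
$3-n$, and the claim follows.
\end{proof}

\subsection{The inequality}

\begin{Tangent}\label{tangent}
There are a real point $P$ and an integer $m\ge1$ with $2n=m^2+m$, such that
$C$ has multiplicity $m$ at $P$ and all lines of its tangent cone at $P$ are
negative.
\end{Tangent}

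\begin{Theorem}\label{comparison}
Let $h$ be a comparison function of degree $n$ that satisfies the Tangent
condition~\ref{tangent}. Let $U$ be a smooth complex potential whose
determinant $\Delta$ vanishes at $P$ to order at least $2m-1$. Then
\[
\W(U)\ge4\pi n .
\]
Equality is possible only if $\Delta$ vanishes identically on $C$.
\end{Theorem}

\begin{proof}
We assume $\W(U)\le4\pi n$, that is $s\le2n$. We show that $\Delta|_C=0$ and
$s=2n$.

\smallskip\noindent{\bf 1. The intersection points.}
The tangent cone of $h$ at $P$ consists of negative lines, and that of $h^\eta$
consists of positive lines. So they have no common line, and $I_P=m^2$. Moreover
$\iota_P=-m$. Hence $I_P-\iota_P=2n$. By Lemma~\ref{count}, every other zero of
$h^\eta$ on $C$ is a real point with $I_p=1$ and positive tangent.

\smallskip\noindent{\bf 2. A one--form and its residues.}
The quotient $\Delta/(hh^\eta)$ is $\Gamma$--periodic. Therefore
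\[
\omega=\frac{\Delta\,da}{h^\eta\,\partial_bh}
\]
is a meromorphic one--form on the normalization of $C$. If $g$ is holomorphic
near a point of $C$, then $g\,da/\partial_bh$ is a regular form there. Its
residues on the branches through this point add up to zero, and it is
holomorphic if the point is smooth \cite[Chapter~IV]{Se}. So the points with
$h^\eta\ne0$ do not contribute to the sum of the residues of $\omega$.

The point $P$ does not contribute either. The leading forms of $h$ and $h^\eta$
at $P$ are coprime binary forms of degree $m$, so they generate all forms of
degree $2m-1$. By Nakayama's lemma, $\Delta$ lies in the ideal $(h,h^\eta)$ of
the local ring at $P$. Thus $\Delta/h^\eta$ agrees on $C$ with a holomorphic
germ.

Now let $p=(a_p,b_p)$ be one of the other real points of $C$. Write
$\eta p=p+\kappa$, and for a germ $g$ at $p$ put
$g^\eta(k)=\overline{g(\eta k-\kappa)}$. Let $\ell=1$ if $a_p\notin\Gamma$, and
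$\ell=a-a_p$ otherwise. Note that $a_p\in\Gamma$ if and only if
$b_p\in\bar\Gamma$. The functions
\[
g=\ell\,h/\vartheta(a),\qquad G=\ell\,\ell^\eta F
\]
are therefore holomorphic near $p$, and $\Delta/(hh^\eta)=-G/(gg^\eta)$. By
Proposition~\ref{determinant}~(iii), $G\ge0$ on the real plane through $p$.

Let $dg(p)=\alpha\,da+\beta\,db$. The tangent of $C$ at $p$ is positive, so
$|\alpha|>|\beta|$. Since $dg^\eta(p)=-\bar\beta\,da-\bar\alpha\,db$, we obtain
\begin{equation}\label{residue}
\operatorname{Res}_p\omega=-\frac{G(p)}{|\alpha|^2-|\beta|^2}\le0 .
\end{equation}

\smallskip\noindent{\bf 3. The boundary term.}
By \eqref{end} and Lemma~\ref{asymptotic}, on the curves $Z_N$ we have
\begin{equation}\label{limit}
b\,(a-r)\longrightarrow nc-\|U\|^2=\tfrac c2\,(2n-s).
\end{equation}
By Lemma~\ref{asymptotic}, \eqref{end} and \eqref{conjugate},
\[
|\omega|=O\bigl(|b|^{s-2n}\,|a-r|\bigr)|db|=o(|b|^{-1})\,|db|
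\qquad\text{on }Z_N .
\]
For $s<2n$ the last step uses the factor $|b|^{s-2n}$. For $s=2n$ it uses that
the limit in \eqref{limit} is zero. Hence $\int_{Z_N}\omega\to0$. By the residue
theorem and \eqref{residue}, $G(p)=0$ at every real point $p\neq P$ of $C$.

\smallskip\noindent{\bf 4. Conclusion.}
As $G\ge0$ on a totally real plane through $p$, we also have $dG(p)=0$. So
$\omega$ is holomorphic at $p$ and vanishes there. On the end of $C$ we may thus
write $\omega=\varphi(b)\,db$, with $\varphi$ holomorphic for large $|b|$. By
step~3 and the maximum principle, $\varphi$ is bounded, and hence holomorphic at
$b=\infty$.

By \eqref{conjugate} the winding number of $h^\eta$ along $Z_N$ tends to
infinity. So the points $p$ accumulate at $b=\infty$, and $\varphi\equiv0$.
Since $C$ is irreducible, $\Delta|_C=0$. Lemma~\ref{asymptotic} now gives $a=r$
on $Z_N$, and \eqref{limit} gives $s=2n$.
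\end{proof}

\section{Weierstra{\ss} potentials}\label{weierstrass}

\subsection{The singularity at the trivial multiplier}

We use the Weierstra{\ss} representation in the following form \cite{Ta1}. For
a conformal immersion $f\colon T\to\R^3$ there are a smooth real function $U$ on
$T$ and a nowhere vanishing solution $\psi$ of \eqref{dirac} on $\C$, with
multipliers $\pm1$, such that
\begin{equation}\label{representation}
\begin{gathered}
d(f_1+if_2)=\psi_1^2dz-\psi_2^2d\bar z,\qquad
df_3=\psi_1\bar\psi_2dz+\bar\psi_1\psi_2d\bar z,\\
\W(f)=\W(U).
\end{gathered}
\end{equation}
The multipliers are the spin structure of $f$. So $f$ is twisted exactly if
$\psi\in\ker D(0)$.

\begin{Periodicity}\label{periodicity}
At the real point $P$ there are two--di\-men\-sional subspaces of $\ker D(P)$
and of $\ker D(P)^*$ such that
\[
\langle\phi_1,\psi_1\rangle=\langle\phi_2,\psi_2\rangle=0
\]
for all $\psi$ in the first subspace and all $\phi$ in the second.
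\end{Periodicity}

\begin{Lemma}\label{four}
The Periodicity condition~\ref{periodicity} implies that $\Delta$ vanishes at
$P$ to order at least four. The potential of a twisted torus in $\R^3$ satisfies
this condition with $P=0$.
\end{Lemma}

\begin{proof}
The dimension $d$ of $\ker D(P)$ is even. The matrix $E$ of
Proposition~\ref{determinant}~(ii) is always $O(|k-P|)$, which suffices if
$d\ge4$. If $d=2$, the Periodicity condition gives $E=O(|k-P|^2)$.

For a twisted torus, $\psi$ and $J\psi$ are linearly independent elements of
$\ker D(0)$. Since $U$ is real, interchanging the two components maps
$\ker D(0)$ to $\ker D(0)^*$. Up to sign and conjugation, the scalar products in
question are the mean values of $\psi_1^2$, $\psi_2^2$ and $\psi_1\bar\psi_2$.
By \eqref{representation} these functions are derivatives of periodic functions,
so their mean values vanish.
\end{proof}

\subsection{The Lam\'e curve and the lower bound}

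\noindent{\it Proof of Theorem~\ref{main}~(i).}
We take $n=3$, $m=2$, $P=0$ and
\[
h=\Dc^3\vartheta+3c^2G_2\,\Dc\vartheta
=b^3\vartheta-3cb^2\vartheta'+3c^2b\,\vartheta''-c^3\vartheta'''
+3c^2G_2\,(b\,\vartheta-c\,\vartheta').
\]
From $\sigma(a)=a-g_2a^5/240+O(a^7)$ we get
\[
\vartheta(a)=a-\tfrac12G_2\,a^3+
\bigl(\tfrac18G_2^2-\tfrac1{240}g_2\bigr)a^5+O(a^7).
\]
Substituting this series gives
\begin{equation}\label{cone}
h=-3c\Bigl((b+cG_2\,a)^2-\tfrac1{12}c^2g_2\,a^2\Bigr)+O(|k|^4).
\end{equation}
So $C$ has multiplicity two at $0$, with tangent lines
$b=-c\bigl(G_2\pm\sqrt{g_2/12}\bigr)a$. If $\Gamma=w(\Z+\tau\Z)$, then
\[
G_2=\frac{\pi^2}{3w^2}E_2^*(\tau),\qquad
\frac{g_2}{12}=\frac{\pi^4}{9w^4}E_4(\tau),\qquad
\pi c=|w|^2\Im\tau .
\]
The slopes of the two tangents therefore have modulus
$\frac\pi3\Im\tau\,|E_2^*\pm\sqrt{E_4}|$. Both are negative lines exactly if
$\tau\in\Hex$. As $\Gamma$ is a multiple of $\Lambda$, the number $\tau$ is the
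modulus of $T$.

Thus the Tangent condition~\ref{tangent} holds. Lemma~\ref{four} and
Theorem~\ref{comparison} give $\W(f)=\W(U)\ge12\pi$. \qed

\medskip
The proof used neither the reality of $U$ nor the fact that $\psi$ has no zeros,
except to verify Lemma~\ref{four}. This yields two further statements.

For the first one we recall the representation in $\R^4=\C^2$ \cite{PP,Ta2}.
Let $f=(f_1,f_2)\colon T\to\C^2$ be a conformal immersion whose normal bundle
has degree zero. Then there are a complex potential $U$ with $\W(f)=\W(U)$, a
real point $P$, and spinors $\psi\in\ker D(P)$ and $\phi\in\ker D(P)^*$ with the
following property. The form $df_1$ equals
$\bar\phi_1\psi_1dz+\bar\phi_2\psi_2d\bar z$, and $df_2$ is the same form with
$J_P\psi$ in place of $\psi$. The point $P$ records the spin structure and the
holomorphic normal bundle. For small $P\ne0$ this bundle is non--trivial.

\begin{Corollary}\label{further}
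Let the modulus of $T$ lie in $\Hex$.
\begin{description}
\item[(i)] There is a neighbourhood of $0$ in the real plane $a+\bar b=0$ such
that every conformal immersion $T\to\R^4$ that can be represented with $P$ in
this neighbourhood satisfies $\W\ge12\pi$.
\item[(ii)] Let $\lambda$ be an eigenvalue of complex multiplicity at least four
of the Dirac operator of a smooth conformal metric on $T$, for the trivial spin
structure. Then $\lambda^2\operatorname{Area}\ge12\pi$.
\end{description}
\end{Corollary}

\begin{proof}
(i) The forms $df_1$, $df_2$ and their conjugates are exact. Hence the spans of
$\psi,J_P\psi$ and of $\phi,J_P\phi$ satisfy the Periodicity
condition~\ref{periodicity}.

The $1$--jets at $0$ of $\vartheta$, $\Dc\vartheta$ and $\Dc^2\vartheta$ are
$a$, $-c$ and $-2cb-3c^2G_2a$. They are linearly independent. So for $P$ near
$0$ there is a unique comparison function of degree three with $h(P)=0$ and
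$dh(P)=0$, and it depends continuously on $P$. By \eqref{cone} it satisfies the
Tangent condition~\ref{tangent} if $P$ is small. Now apply Lemma~\ref{four} and
Theorem~\ref{comparison}.

(ii) By conformal covariance, the $\lambda$--eigenspace for the metric
$e^{2u}|dz|^2$ is isomorphic to $\ker D(0)$ for $U=\lambda e^u/2$. Moreover
$\W(U)=\lambda^2\operatorname{Area}$. By Proposition~\ref{determinant}~(ii),
$\Delta$ vanishes at $0$ to order at least four, and Theorem~\ref{comparison}
applies.
\end{proof}

For comparison, the Pl\"ucker formula of \cite{FLPP} gives the lower bound
$4\pi$ in (ii), in every conformal class.

\subsection{The hexagonal triple cover}

It remains to construct twisted hexagonal tori with energy close to $12\pi$. We
start from a branched cover of the sphere and replace its branch points by
Enneper surfaces. This kind of bubbling is known from \cite{Ma}.

\medskip
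\noindent{\it Proof of Theorem~\ref{main}~(ii).}
By (i) the infimum is at least $12\pi$. Let $\Lambda=\Z+\rho\Z$, and let $\wp$
be the Weierstra{\ss} function of $\Lambda$. On a torus
$\W=\frac12\int|A^\circ|^2d\mu$, where $A^\circ$ is the trace--free second
fundamental form, and this integrand is M\"obius invariant.

\smallskip\noindent{\bf 1. The branched cover.}
The function $g=\wp'$ has degree three, and $g'=6\wp^2$. So $g$ has exactly
three branch points, namely $0$ and the two zeros of $\wp$, and its local degree
is three at each of them. Let $f_0$ be the composition of $g$ with the inverse
stereographic projection onto $S^2\subset\R^3$. Away from the branch points,
$f_0$ satisfies \eqref{representation} with
\[
\psi=\frac{\sqrt{12}}{1+|g|^2}\,\bigl(\wp,\ \bar\wp\,g\bigr).
\]
This spinor is doubly periodic. All modifications below take place in finitely
many small disjoint discs, and $H_1(T)$ is generated by loops that avoid them.
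The resulting immersions are therefore twisted.

\smallskip\noindent{\bf 2. Removing the branch points.}
After a M\"obius transformation of $\R^3\cup\{\infty\}$, near a branch point we
have $f_0=(w^3,0)\in\C\times\R$, for a holomorphic coordinate $w$ on
$|w|<3\delta$. Let $\chi$ be a cutoff function that equals $1$ on $|w|\le\delta$
and $0$ on $|w|\ge2\delta$. We replace $f_0$ there by
\[
f_\varepsilon=(w^3,0)+\chi\cdot
\bigl(-3\varepsilon^2\bar w,\ 3\varepsilon\Re w^2\bigr),
\]
and undo the M\"obius transformation.

On $|w|\le\delta$ this is a conformal parametrization of a piece of Enneper's
surface, with metric $9(|w|^2+\varepsilon^2)^2|dw|^2$. On that piece
$\frac12\int|A^\circ|^2d\mu=-\int K\,d\mu<4\pi$. Outside these three discs,
$f_\varepsilon$ is $O(\varepsilon)$--close in $C^2$ to the umbilic immersion
$f_0$. Hence, for small $\varepsilon$, $f_\varepsilon$ is a smooth immersion
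with
\[
\W(f_\varepsilon)\le12\pi+O(\varepsilon^2).
\]
Its metric has a Beltrami coefficient of size $O(\varepsilon)$, uniformly on
$T$.

\smallskip\noindent{\bf 3. Restoring the conformal class.}
The modulus of the conformal structure with Beltrami coefficient $\mu$ depends
continuously on $\mu\in L^\infty$, and it equals
\[
\rho-2i\int_T\mu\,dx\,dy+O(\|\mu\|_\infty^2).
\]
Choose four more small disjoint discs, on which $f_\varepsilon=f_0$. On the
$j$--th disc write $f_0=(v_j,0)$ after a M\"obius transformation, with $v_j$
holomorphic and $v_j'\neq0$. Replace this by $(v_j,\sqrt{s_j}\,\varphi_j)$,
where $s_j\ge0$ and $\varphi_j$ is a smooth real function with compact support
in the disc. This changes $\W$ by $O(s_j)$. It adds
$s_j(\dbar\varphi_j)^2/|v_j'|^2+O(s_j^2)$ to the Beltrami coefficient.

We take for $\varphi_j$ cut--off plane waves of high frequency. By choosing
their directions we can make the arguments of the four numbers
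\[
Q_j=-2i\int(\dbar\varphi_j)^2|v_j'|^{-2}dx\,dy
\]
as close as we like to those of $1,i,-1,-i$. Then every $\xi\in\C$ can be
written as $\sum_js_j(\xi)Q_j$, with continuous functions
$0\le s_j(\xi)=O(|\xi|)$.

The immersion with parameters $\varepsilon$ and $s_j(\xi)$ has modulus
$\tau(\varepsilon,\xi)=\rho+\xi+O(\varepsilon+|\xi|^2)$. For a suitable constant
$L$ and small $\varepsilon$, the continuous map
$\xi\mapsto\xi+\rho-\tau(\varepsilon,\xi)$ sends the disc
$|\xi|\le L\varepsilon$ into itself. By Brouwer's theorem it has a fixed point.
The corresponding torus is twisted, has modulus exactly $\rho$, and satisfies
$\W\le12\pi+O(\varepsilon)$. \qed

\begin{thebibliography}{MMMM}

\bibitem[B-E]{BE} W.~Bergweiler, A.~Eremenko: Green's function and
anti--holomorphic dynamics on a torus. Proc.\ Amer.\ Math.\ Soc.\ {\bf 144}
(2016).

\bibitem[B-P-P]{BPP} C.~Bohle, F.~Pedit, U.~Pinkall: The spectral curve of a
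quaternionic holomorphic line bundle over a 2--torus. Manuscripta Math.\
{\bf 130} (2009).

\bibitem[B-T]{BT} C.~Bohle, I.~A.~Taimanov: Euclidean minimal tori with planar
ends and elliptic solitons. Int.\ Math.\ Res.\ Not.\ (2015).

\bibitem[D-P]{DP} E.~D'Hoker, D.~H.~Phong: Calogero--Moser systems in $SU(N)$
Seiberg--Witten theory. Nuclear Phys.\ B {\bf 513} (1998).

\bibitem[F-L-P-P]{FLPP} D.~Ferus, K.~Leschke, F.~Pedit, U.~Pinkall:
Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates
and energy estimates of harmonic 2--tori. Invent.\ Math.\ {\bf 146} (2001).

\bibitem[Kh]{Kh} A.~G.~Khovanskii: The index of a polynomial vector field.
Funct.\ Anal.\ Appl.\ {\bf 13} (1979).

\bibitem[Kr]{Kr} I.~M.~Krichever: Elliptic solutions of the
Kadomtsev--Petviashvili equation and integrable systems of particles. Funct.\
Anal.\ Appl.\ {\bf 14} (1980).

\bibitem[Ku]{Ku} P.~Kuchment: Floquet theory for partial differential
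equations. Birkh\"auser, Basel (1993).

\bibitem[Kus]{Kus} R.~Kusner: Comparison surfaces for the Willmore problem.
Pacific J.\ Math.\ {\bf 138} (1989).

\bibitem[L-W]{LW} C.--S.~Lin, C.--L.~Wang: Elliptic functions, Green functions
and the mean field equations on tori. Ann.\ of Math.\ {\bf 172} (2010).

\bibitem[L-Y]{LY} P.~Li, S.~T.~Yau: A new conformal invariant and its
applications to the Willmore conjecture and the first eigenvalue of compact
surfaces. Invent.\ Math.\ {\bf 69} (1982).

\bibitem[Ma]{Ma} N.~Marque: Minimal bubbling for Willmore surfaces. Int.\
Math.\ Res.\ Not.\ (2021).

\bibitem[M-N]{MN} F.~C.~Marques, A.~Neves: Min--max theory and the Willmore
conjecture. Ann.\ of Math.\ {\bf 179} (2014).

\bibitem[N-W]{NW} R.~Ni, P.~Wang: The Willmore conjecture for 2--tori in the
$n$--sphere. arXiv:2612.14351 (2026).

\bibitem[P-P]{PP} F.~Pedit, U.~Pinkall: Quaternionic analysis on Riemann
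surfaces and differential geometry. Doc.\ Math., Extra Volume ICM 1998, Vol.~II.

\bibitem[Pi]{Pi} U.~Pinkall: Regular homotopy classes of immersed surfaces.
Topology {\bf 24} (1985).

\bibitem[Sch]{Sch} M.~U.~Schmidt: A proof of the Willmore conjecture.
arXiv:math/0203224 (2002).

\bibitem[Se]{Se} J.--P.~Serre: Algebraic groups and class fields. Springer,
New York (1988).

\bibitem[Si]{Si} B.~Simon: Trace ideals and their applications, second edition.
Amer.\ Math.\ Soc., Providence (2005).

\bibitem[Ta-1]{Ta1} I.~A.~Taimanov: Modified Novikov--Veselov equation and
differential geometry of surfaces. Amer.\ Math.\ Soc.\ Transl.\ {\bf 179}
(1997).

\bibitem[Ta-2]{Ta2} I.~A.~Taimanov: Surfaces in the four--space and the
Davey--Stewartson equations. J.\ Geom.\ Phys.\ {\bf 56} (2006).

\end{thebibliography}
\end{document}
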